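# A mirror theorem for GIT quotients beyond the affine case, and the reduction conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a reductive group $G$ act on a smooth variety or Deligne–Mumford stack $X$ whose coarse space is projective over an affine variety. Suppose the GIT quotient $Y$ is a proper orbifold. We construct a big $I$-function from the equivariant Gromov–Witten theory of $X$ and prove that it lies on the Givental cone of $Y$. For affine $X$ it is the $I$-function of Cheong, Ciocan-Fontanine and Kim. For projective $X$ and a torus $G$, the theorem proves the reduction conjecture of Iritani and Sanda. We also deduce the abelian/non-abelian correspondence for free quotients of arbitrary smooth projective varieties.

## 1. Introduction

### 1.1. Previous results

Cheong, Ciocan-Fontanine and Kim [CCK] attached a big $I$-function to an orbifold GIT quotient $Y$ of an **affine** variety. They proved that it lies on the Givental cone $\mathcal L_Y$ if $Y$ has a torus action with isolated fixed points and isolated one-dimensional orbits. Zhou [Zh] proved quasimap wall-crossing in all genera with no torus action; see also Wang [Wa]. Webb [We] abelianized the $I$-function, and Sultani and Webb [SW] added certain twisted-sector insertions. In all these results the prequotient is affine, so it contains no rational curves.

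For a smooth projective variety $X$ with an action of a torus $T$ and a free quotient $Y=X/\!/T$, Iritani and Sanda proposed the following generalization ([I1, Conjecture 1.8], [I2]).

**Reduction conjecture.** *The discrete Fourier transform*
$$z\sum_{[\beta]\in N_1^T(X)/N_1(X)}\kappa\big(\widehat{\mathcal S}^{-\beta}J_X(\tau)\big)\,\widehat S^{\beta}$$
*of the equivariant $J$-function is supported in the dual of the GIT chamber and lies on $\mathcal L_Y$.*

Here $\widehat{\mathcal S}^\beta$ is the shift operator and $\kappa$ is the Kirwan map. To my knowledge, the following cases were known.

- Iritani [I1, Theorem 1.13] proved it when $T=\mathbb C^*$ and $Y$ is a fixed divisor with normal weight $\pm1$.
- Gu, Yu and Yu [GYY] proved it for the highest and lowest quotients in their $\mathbb C^*$-wall-crossings.
- Analogues with $X$ a vector bundle hold for projective bundles [IK], toric bundles [Ko] and partial flag bundles [CK].

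There is also Woodward's localized adiabatic limit theorem [Wo, Theorem 1.6]. For a projective variety and a connected group, it expresses a localized gauged potential through a quantum Kirwan map defined by affine gauged maps. González and Woodward [GW] proved abelianization formulas in that framework. Our series is an analogue of Woodward's potential, so for such targets and primary insertions Theorem A overlaps with his theorem. We do not use that theory. Its relation to the reduction conjecture is left as a question in [I1, I2].

### 1.2. Results

Cohomology has complex coefficients, and odd classes obey the usual sign rule. Curve classes are taken in rational homology.

Let $G$ be a reductive group, not necessarily connected. A *polarized $G$-stack* is a smooth separated Deligne–Mumford (DM) stack $X$ with a $G$-action such that:

- $\mathfrak X=[X/G]$ is connected and is the quotient of a quasi-projective scheme by a linear algebraic group;
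- the coarse space $\underline X$ is projective over an affine $G$-variety $X_0$ and carries a $G$-linearized ample line bundle $L$.

Write $IX$ for the inertia stack. Let $t(z)=\sum_a t_a\phi_a(z)$, with finitely many formal variables $t_a$ and arbitrary $\phi_a\in H_G^*(IX)[z]$. In §3 we define a series $I(t)$ with values in $H^*(IY)[z^{\pm1}]$.

**Theorem A.** *Let $X$ be a polarized $G$-stack. Assume that $X^{ss}=X^s\neq\emptyset$ and that $Y=[X^{ss}/G]$ is proper. Then $I(t)$ is supported in the dual of the GIT chamber and lies on $\mathcal L_Y$. Explicitly, with $\mathcal J_Y$ as in (2.1),*
$$I(t)=\mathcal J_Y\big([I(t)]_+-z\big),$$
*where $[\,\cdot\,]_+$ keeps the non-negative powers of $z$.*

The series has a closed formula. Let $G$ be connected, with maximal torus $T$, Weyl group $W$ and equivariant parameters $\lambda$. For a rational cocharacter $k$ of $T$ and $g\in T$, put
$$g_k=e^{-2\pi i k},\qquad \epsilon(k)=(-1)^{\sum_{\alpha>0}\lfloor\alpha(k)\rfloor},\qquad \Delta=\prod_{\alpha>0}\alpha,\qquad \Delta_g=\prod_{\alpha>0,\ \alpha(g)=1}\alpha,$$
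where $\alpha$ runs over roots. For rational numbers $b$ and $\theta$, put
$$\gamma(\omega;b,\theta)=\frac{\prod_{c\le0}(\omega+cz)}{\prod_{c\le b}(\omega+cz)},\qquad c\in b-\theta+\mathbb Z .$$

**Theorem B.** *Suppose in addition that $X$ is a smooth projective variety and $G$ is connected. For each $k$ there is a unique series $A_k$ with coefficients in $H_T^*(X^{g_k})(\!(z^{-1})\!)$ whose restriction to each component $B$ of $X^T$ is*
$$A_k|_B=Q^{\sigma_B(k)}\prod_a\gamma(\omega_a;\chi_a(k),0)\cdot\big(\mathcal J_X(t)|_B\big)(\lambda+kz).$$
*Here $\omega_a$ are the equivariant Chern roots of the normal bundle of $B$, $\chi_a$ are their weights, and $\sigma_B(k)$ is the constant section class of §3.2. For $g$ of finite order and $\pi:[(X^{ss})^g/T]\to IY$, we have*
$$\Delta_g\,\pi^*I(t)=\sum_{k:\ g_k=g}\epsilon(k)\,\Delta(\lambda+kz)\,A_k|_{(X^{ss})^g}.$$
*These equations determine $I(t)$.*

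**Corollary C.** *The reduction conjecture holds, with curve classes taken modulo torsion, for tori of every rank and for every chamber with a free quotient.*

**Corollary D.** *If the restriction $\kappa:H_G^*(IX)\to H^*(IY)$ is surjective, then every point of $\mathcal L_Y$ is of the form $I(t)$. In particular, suppose a connected group $G$ acts on a smooth projective variety $X$, freely on $X^{ss}$. Then the $T$-equivariant genus-zero theory of $X$ determines the whole genus-zero theory of $X/\!/G$.*

For the last result, let $X$ be a smooth projective variety and $G$ connected. Assume that $G$ and $T$ act freely on their respective semistable loci, with quotients $Y$ and $Y_T$. By [ES, Ma] there is an isomorphism $j$ from the $W$-anti-invariant part of $H^*(Y_T)$ to $H^*(Y)$ with $j(\Delta\,\kappa_T(a))=\kappa_G(a)$ for $a\in H_G^*(X)$. Let $\Theta_\tau$ be the fundamental solution of the quantum connection (§2). Specialize the Novikov variables of $Y_T$ by $Q^\beta\mapsto\epsilon(k)Q^{\bar\beta}$, where $k$ and $\bar\beta$ are the images of $\beta$ in $H_2(BT)$ and $H_2^G(X)$.

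**Corollary E.** *There is a formal map $\varphi:H^*(Y_T)^W\to H^*(Y)$ such that*
$$\Theta^Y_{\varphi(\tau)}=j\,\Theta^{Y_T}_\tau\,j^{-1}.$$

This is the correspondence predicted in [BCK, CKS], expressed through fundamental solutions.

Besides the reduction conjecture, the new features are that $X$ may be a stack, need be neither affine nor projective, and may carry descendant and twisted-sector insertions. We treat only genus zero and proper $Y$. Unlike [CCK, Zh], we do not allow singularities in the unstable locus.

### 1.3. The idea

We construct an orbifold $M$ with a $GL_n$-action such that $[M/GL_n]$ contains $\mathfrak X$ as an open substack, while $Y$ appears in $M$ as a **fixed component**. The restriction of $\mathcal J_M$ to this component lies on a twisted cone of $Y$. We show that its discrete Fourier transform equals its stationary-phase Fourier transform, and the latter lies on $\mathcal L_Y$. Setting one Novikov variable to zero then gives $I(t)$.

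Applying stationary phase to quantum Riemann–Roch goes back to Coates and Givental [CG] and to Iritani and Koto [IK]. The comparison of the two transforms for a fixed divisor is Iritani's [I1]. The new steps are the use of $M$ and a Wronskian identity that makes the comparison work for $GL_n$ and on twisted sectors.

## 2. The Givental cone

We use the orbifold conventions of [AGV, CCK]. Cohomology of the rigidified inertia stack is identified with that of the inertia stack by pullback. Let $\mathcal K_{0,1+m}(X,d)$ be the stack of twisted stable maps, and let $\psi_i$ be the coarse cotangent classes. Put
$$\mathcal J_X(t)=z+t(z)+\sum_{d,m}\frac{Q^d}{m!}\,\widetilde{\mathrm{ev}}_{0*}\left(\frac{\prod_{i=1}^m \mathrm{ev}_i^*t(-\psi_i)}{z-\psi_0}\cap[\mathcal K_{0,1+m}(X,d)]^{\mathrm{vir}}\right).\tag{2.1}$$
Here $\widetilde{\mathrm{ev}}_{0*}$ is the pushforward, multiplied by the order of the marking and followed by inversion. Evaluation maps are proper for a polarized $G$-stack. So the coefficients of $\mathcal J_X(t)$ lie in $H_G^*(IX)(\!(z^{-1})\!)$, with no localization.

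Let $Y$ be as in Theorem A. A *base* is a $\mathbb C$-algebra $R$ with a nilpotent ideal $\mathfrak n$ and a continuous homomorphism from the Novikov ring that sends $Q^d$ into $\mathfrak n$ for $d\neq0$. We also use inverse limits of bases. The cone is
$$\mathcal L_Y(R)=\{\mathcal J_Y(t):t\in H^*(IY)[z]\otimes\mathfrak n\}.$$

Let $\Theta_\tau=\mathrm{id}+O(z^{-1})$ be the fundamental solution, defined by $\Theta_\tau(a)=\partial_a\mathcal J_Y(\tau)$. It satisfies $z\partial_a\Theta_\tau=\Theta_\tau\circ(a\star_\tau)$. Givental's description of the cone ([Gi]; see [Ts] for orbifolds) is
$$\mathcal L_Y(R)=\{z\Theta_\tau\xi:\ \tau\in H^*(IY)\otimes\mathfrak n,\ \ \xi\in1+H^*(IY)[z]\otimes\mathfrak n\}.\tag{2.2}$$
The pair $(\tau,\xi)$ is determined by the point. The next lemma is a form of an argument in [CG, §8].

**Lemma 2.1.**

1. *If $a\in\mathfrak n$ and $b\in1+\mathfrak n$, multiplication by $b\,e^{a/z}$ preserves $\mathcal L_Y(R)$.*
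2. *For $s\in\mathbb C$, the operator $\exp(sz\partial_y^2)$ preserves $\mathcal L_Y(R[y])$.*

*Proof.* Part 1 follows from (2.2) and $\Theta_{\tau+a}=e^{a/z}\Theta_\tau$.

For part 2, write the given point as $z\Theta_\tau\xi$ and put $\nabla=z\partial_y+(\partial_y\tau)\star$. With this initial value, solve
$$\partial_s\tau=(\partial_y\tau)\star(\partial_y\tau),\qquad z\,\partial_s\xi=\nabla^2\xi-(\partial_s\tau)\star\xi .$$
The right side of the second equation is divisible by $z$. Modulo $\mathfrak n^2$ the system is $\partial_s\tau=0$, $\partial_s\xi=z\partial_y^2\xi+\partial_y^2\tau$, and this linear operator is locally nilpotent. Induction on powers of $\mathfrak n$ therefore gives a solution polynomial in $s$. The resulting points of the cone satisfy $\partial_s(z\Theta_\tau\xi)=\Theta_\tau\nabla^2\xi=z\partial_y^2(z\Theta_\tau\xi)$. ∎

Let $E$ be a vector bundle on $Y$ and let $\mathbf c=\exp(\sum_{j\ge1}s_j\,\mathrm{ch}_j)$. On $IY$, let $E_\theta$ be the eigenbundle with eigenvalue $e^{2\pi i\theta}$, where $0\le\theta<1$. The *twisted* function $\mathcal J_Y^{\mathrm{tw}}$ is obtained from (2.1) by multiplying the virtual class by $\mathbf c(R\pi_*u^*E)$ and dividing the pushforward by $\mathbf c(E_0)$. Here $\pi$ is the universal curve and $u$ the universal map.

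We use Tseng's orbifold quantum Riemann–Roch theorem ([Ts]; [CCIT, Theorem 4.1], with $z$ replaced by $-z$). It says that the twisted cone is the image of $\mathcal L_Y$ under multiplication by
$$\exp\Big(\sum_\theta\ \sum_{l,m\ge0,\ l+m\ge2}s_{l+m-1}\frac{B_m(\theta)}{m!}\,\mathrm{ch}_l(E_\theta)\,(-z)^{m-1}\Big),\tag{2.3}$$
where $B_m$ are the Bernoulli polynomials.

## 3. The $I$-function

In §§3.1–3.3, $X$ is any polarized $G$-stack and $Y=[X^\circ/G]$ is any open separated DM substack of $\mathfrak X$. We use virtual localization [GP] in the generality of [AKLPR]. As usual for stacks, tori are replaced by finite covers when necessary, so weights may be rational.

### 3.1. Definition

Let $\mathbb P_r$ be the $r$-th root stack of $\mathbb P^1$ at $\infty$. A *gauged map* consists of:

- a genus-zero twisted curve $(C,x_\star,x_1,\dots,x_m)$;
- a degree-one map $\rho:C\to\mathbb P_r$ that is an isomorphism near $\infty$, with $x_\star=\rho^{-1}(\infty)$;
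- a representable map $u:C\to\mathfrak X$ whose $G$-bundle is pulled back from $\mathbb P_r$.

We require every $\rho$-contracted component on which $u^*L$ has degree zero to have at least three special points. The class of the gauged map is $\beta=u_*[C]\in H_2(\mathfrak X;\mathbb Q)$.

The markings $x_i$ evaluate to the rigidification of $[IX/G]$. Since $x_\star$ is canonically $B\mu_r$, it evaluates to the unrigidified inertia stack $I\mathfrak X$. Let $\mathrm{ev}_\star$ be this evaluation followed by inversion.

Gauged maps with $u(x_\star)\in Y$ form an open substack of a Hom stack, as in [CCK, §2.4]. This stack is DM. Indeed, the generic point of the main component maps to $Y$, so only finitely many automorphisms of the bundle preserve $u$, and stability controls the remaining automorphisms. It is separated, because $Y$ and stacks of stable maps are separated, and a bundle on a smooth surface is determined by its restriction to the complement of a finite set. It has the perfect obstruction theory $(R\pi_*u^*\mathbb T_{\mathfrak X})^\vee$ relative to the smooth stack of the data $(C,x_\star,x_i,\rho)$.

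Let $\mathbb C^*$ act on $\mathbb P^1$ with tangent weight $z$ at $0$. Let $F_{\beta,m}$ be the fixed locus in this stack, taken over all $r$. Writing $\mathrm{eu}$ for the equivariant Euler class, define
$$I(t)=z\sum_{\beta,m}\frac{Q^\beta}{m!}\,\mathrm{ev}_{\star*}\left(\frac{\prod_{i=1}^m\mathrm{ev}_i^*t(-\psi_i)}{\mathrm{eu}(N^{\mathrm{vir}})}\cap[F_{\beta,m}]^{\mathrm{vir}}\right).\tag{3.1}$$
Properness and convergence are proved below.

If $X$ is an affine variety, all bubbles are constant and $I(0)$ is $z$ times the small $I$-function of [CCK]. The markings then supply the exponential factor in their big $I$-function.

**Remark 3.1.** Suppose $G\subset G'$ with $G'$ reductive. Then $X'=[(X\times G')/G]$ is a polarized $G'$-stack with $[X'/G']=\mathfrak X$ and $[IX'/G']=[IX/G]$. The semistable locus in $\mathfrak X$ is unchanged. Since $G'/G$ is affine and $\rho_*\mathcal O_C=\mathcal O$, a $G$-bundle on $C$ comes from $\mathbb P_r$ exactly when the induced $G'$-bundle does. So $(X,G)$ and $(X',G')$ have the same gauged maps and the same series (3.1).

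We may therefore assume that $G$ is connected for the rest of §3.

### 3.2. The classes $A_k$

Let $k$ be a rational cocharacter of $T$ with $rk$ integral. Let $\mathcal P_k$ be the $\mathbb C^*$-equivariant $T$-bundle on $\mathbb P_r$ whose line bundle for a character $\chi$ has degree $\chi(k)$, weight $\chi(k)z$ at $0$, and weight $0$ at $\infty$.

Gauged maps to $[X/T]$ whose bundle is identified with $\mathcal P_k$ are stable sections of the Seidel space $\mathcal P_k\times_TX\to\mathbb P_r$. We impose no condition on $u(x_\star)$ here. These sections form a DM stack with an action of $T\times\mathbb C^*$, of finite type for fixed $k,\beta,m$. Let $F_k$ be its $\mathbb C^*$-fixed locus.

Let $X^g$ be the stack of pairs consisting of a point $x$ and an isomorphism $x\cong gx$. For a variety it is the fixed locus of $g$. Evaluation gives a $T$-equivariant map $\mathrm{ev}_\star:F_k\to X^{g_k}$.

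**Lemma 3.2.** *For fixed $\beta$ and $m$, this map is proper.*

*Proof.* Take a family over the generic point of a discrete valuation ring, and suppose its value at $\infty$ has a limit. Embed $X_0$ in a representation of $T$. The $\mathbb C^*$-fixed sections of the associated vector bundle on $\mathbb P_r$ form a vector space that maps injectively to the fibre at $\infty$. Hence the induced section of $\mathcal P_k\times_TX_0$ has a limit.

Our stable maps land in the preimage of the extended section. This preimage is proper over the valuation ring and has projective coarse space. By [AV], after a finite base change, the stable maps have a unique limit, and it is $\mathbb C^*$-fixed.

It remains to exclude a bubble over $\infty$. The group $\mathbb C^*$ acts trivially on that fibre, and hence on such a bubble. The node joining the bubble to the main component would then have a smoothing parameter of nonzero weight. It could not be smoothed within the fixed locus, which is a contradiction. ∎

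Define $A_k$ by formula (3.1), applied $T$-equivariantly to $F_k$. By Lemma 3.2 its coefficients lie in the **non-localized** ring $H_T^*(X^{g_k})(\!(z^{-1})\!)$.

Let $B$ be a component of the $T$-fixed locus on which $T$ acts trivially, so that $[B/T]=B\times BT$. Each component $B_h$ of $IB$ is then a $T$-fixed component of every $X^g$. Over $B_h$, let the normal bundle $N_B$ have equivariant Chern roots $\omega_a$, with $T$-weights $\chi_a$ and ages $\theta_a\in[0,1)$. Let $\sigma_B(k)$ be the class of a constant section through $B$.

**Lemma 3.3.** *We have*
$$A_k|_{B_h}=Q^{\sigma_B(k)}\prod_a\gamma(\omega_a;\chi_a(k),\theta_a)\cdot\big(\mathcal J_X(t)|_{B_h}\big)(\lambda+kz).\tag{3.2}$$
*The coefficients on the right are rational functions of $(\lambda,z)$, expanded at $z=\infty$.*

*Proof.* Apply $T$-localization to $F_k$. A fixed map over $B_h$ has a constant main component $C_0$ in $B$, with monodromy $h$ at $0$. Such components are parametrized by $B_h$. Over $0$ there is either nothing, or one marking, or a $T$-fixed stable map to $X$. The fixed loci and their virtual classes are the corresponding fibre products over the rigidified inertia stack, as in [CCK, §3.3]. On the fibre over $0$, the weight $\lambda$ is replaced by $\lambda+kz$.

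Suppose there is a bubble, attached at a node of order $s$. By the normalization sequence, the virtual normal bundle is the sum of five terms:

1. the virtual normal bundle of the bubble;
2. the smoothing of the node, with Euler class $(z-\psi_0)/s$;
3. minus the invariant part of $N_B$ at the node;
4. the motion of the attaching point, with Euler class $z$;
5. $R\Gamma(C_0,N_B)$.

Terms 1–3 give the localization formula for the sum in (2.1), restricted to $B_h$ and evaluated at $\lambda+kz$. The factor $s$ is the order that appears in $\widetilde{\mathrm{ev}}_{0*}$. Term 4 cancels the prefactor $z$ in (3.1). The two cases without a bubble give the terms $z$ and $t(z)$ of (2.1).

In each case it remains to multiply by $\mathrm{eu}(N_{B_h/X^{g_k}})/\mathrm{eu}\,R\Gamma(C_0,N_B)$. Consider a root with data $(\omega,\chi,\theta)$, and put $b=\chi(k)$. Local sections at $0$ vanish to orders $j\in\theta+\mathbb Z_{\ge0}$ and have weights $\omega+(b-j)z$. The Čech complex shows that this root contributes
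$$\prod_{c\le b}(\omega+cz)\Big/\prod_{c<0}(\omega+cz),\qquad c\in b-\theta+\mathbb Z,$$
to $\mathrm{eu}\,R\Gamma(C_0,N_B)$. It contributes $\omega$ to $\mathrm{eu}(N_{B_h/X^{g_k}})$ exactly when $b-\theta\in\mathbb Z$. The quotient is $\gamma(\omega;b,\theta)$. ∎

For a variety and integral $k$, (3.2) is the usual formula for the shift operator [I1].

### 3.3. Abelianization

The next argument follows Webb's treatment of the affine case [We].

**Proposition 3.4.** *The stack $F_{\beta,m}$ is a disjoint union of pieces indexed by Weyl orbits $[k]$, each proper over $IY$. Let $I_{[k]}$ be their contribution to (3.1). For $g\in T$ of finite order and $\pi:[(X^\circ)^g/T]\to IY$,*
$$\Delta_g\,\pi^*I_{[k]}=\sum_{k'\in Wk,\ g_{k'}=g}\epsilon(k')\,\Delta(\lambda+k'z)\,A_{k'}|_{(X^\circ)^g}.\tag{3.3}$$
*Moreover, $\Delta_g\pi^*$ is injective on the cohomology of the part $[(X^\circ)^g/Z_G(g)]$ of $IY$.*

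*Proof.* The bundle of a fixed gauged map is $\mathbb C^*$-equivariant. The action at $\infty$ is trivial, because points of $Y$ have finite automorphism groups. On each standard chart of $\mathbb P_r$, an equivariant bundle is pulled back from the fixed point. The bundle is therefore determined by its rational cocharacter at $0$. So it is induced from some $\mathcal P_k$, with $k$ unique up to $W$.

Evaluation at $\infty$ identifies its equivariant automorphism group with the parabolic subgroup $P_k\subset Z_G(g_k)^\circ$ whose roots satisfy $\alpha(k)\in\mathbb Z_{\ge0}$. The bundle is equivariantly rigid, since $H^1(\mathrm{ad}\,\mathcal P_k)$ has no $\mathbb C^*$-fixed part. So the stack of these equivariant bundles is $\bigsqcup_{[k]}BP_k$.

The piece of type $[k]$ is thus $[F_k^\circ/P_k]$, where $F_k^\circ\subset F_k$ is the part lying over $X^\circ$. With $g=g_k$, evaluation factors as
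$$[F_k^\circ/P_k]\longrightarrow[(X^\circ)^g/P_k]\longrightarrow[(X^\circ)^g/Z_G(g)].$$
The first map is proper by Lemma 3.2. The second is a bundle with projective fibre $Z_G(g)/P_k$.

Use the triangle relating $\mathbb T_{\mathfrak X}$, $T_X$ and $\mathrm{Lie}(G)$. Its fixed part shows that the virtual class of the piece is the $P_k$-equivariant virtual class of $F_k^\circ$. Its moving part shows that $1/\mathrm{eu}(N^{\mathrm{vir}})$ acquires the extra factor $\mathrm{eu}\big(R\Gamma(\mathrm{ad}\,\mathcal P_k)^{\mathrm{mov}}\big)$.

Now apply the Gysin formula for the flag bundle. The $T$-fixed points of its fibre correspond to the $k'$ in (3.3). The tangent weights at $k'$ are the roots with $\alpha(k')\in\mathbb Z_{<0}$. Their product divides $\Delta_g$, so after multiplication by $\Delta_g$ the Gysin formula has no denominators. The coefficient of $A_{k'}$ is
$$\Delta_g\,\frac{\mathrm{eu}\big(R\Gamma(\mathrm{ad}\,\mathcal P_{k'})^{\mathrm{mov}}\big)}{\prod_{\alpha(k')\in\mathbb Z_{<0}}\alpha}=\Delta_g\prod_\alpha\gamma(\alpha;\alpha(k'),0)^{-1}.$$
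Put $b=\alpha(k')$. The pair of roots $\pm\alpha$ contributes $(-1)^{\lfloor b\rfloor}(\alpha+bz)$ to the last product if $b\notin\mathbb Z$. It contributes $(-1)^b(\alpha+bz)/\alpha$ if $b\in\mathbb Z$. This proves (3.3).

Finally, $\pi$ is an affine bundle over a bundle of complete flag varieties. The fibre integral of $\Delta_g$ is a nonzero constant, which gives injectivity. ∎

### 3.4. Convergence and support

**Lemma 3.5.** *Under the hypotheses of Theorem A, every nonzero class in (3.1) has positive $L$-degree. Only finitely many classes $\beta$ and types $[k]$ occur below any bound on this degree.*

*Proof.* After replacing $L$ by a power, embed $\underline X$ equivariantly in $\mathbb P(V_1)\times V_0$, where $V_0,V_1$ are representations and $L=\mathcal O(1)$. Consider a fixed section of type $k$ with value $([v_1],v_0)$ at $\infty$. Then $\chi(k)\ge0$ for all weights $\chi$ occurring in $v_0$. The degree of the main component is $-\min\chi(k)$, where $\chi$ runs over the weights occurring in $v_1$.

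The value at $\infty$ is stable. By the Hilbert–Mumford criterion, this piecewise linear function of $k$ is positive away from $0$ on the cone defined by the weights of $v_0$. There are finitely many possible sets of weights. So the degree is at least $\delta\|k\|$ for a uniform $\delta>0$.

The denominators of $k$ are bounded in terms of the automorphism groups of $Y$. Nonconstant bubbles have positive degree. For fixed $k$, sections of bounded degree have finitely many classes. The lemma follows. ∎

Let $\Lambda$ be the completion, by $L$-degree, of the algebra of the monoid generated by these classes and by the classes of genus-zero stable maps to $Y$. Then $I(t)$ is defined over $\Lambda[[t]]$, and
$$I(t)\equiv z+\kappa(t(z))\pmod{(Q,t^2)}.\tag{3.4}$$

Lemma 3.5 applies to every linearization in the chamber, which proves the support statement of Theorem A. **Theorem B** follows from Lemma 3.3 and Proposition 3.4. Uniqueness of $A_k$ holds because restriction to the fixed locus is injective for the smooth projective variety $X^{g_k}$.

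## 4. Realizing the quotient as a fixed component

We now assume the hypotheses of Theorem A, with $G$ any reductive group.

### 4.1. The stack $M$

Choose an embedding $G\subset SL_n$ with $n\ge2$. It gives a rank $n$ bundle $E$ on $\mathfrak X$ with trivial determinant. Let
$$\mathcal V=[(X\times\mathrm{Mat}_n)/G]$$
be the total space of $E\otimes\mathbb C^n$, and let $K=GL_n$ act on the factor $\mathbb C^n$. There is a function $\det:\mathcal V\to\mathbb A^1$. Consider the open substacks
$$N=[(X^{ss}\times\mathrm{Mat}_n)/G],\qquad X'=\{\det\neq0\}=[(X\times GL_n)/G].$$

Both lie in the $G$-stable locus for the linearization $L$. For $N$, this holds because the projection to $X$ is affine. For $X'$, the group $G$ acts freely with closed orbits on the affine variety $X_0\times GL_n$. So all points of $\underline X\times GL_n$ are stable. Invariant sections extend over $\underline X\times\mathrm{Mat}_n$ after multiplication by a power of $\det$.

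Apply Kirwan's partial desingularization [Ki2] to $\mathcal V^{ss}$, in the form of [ER, Theorem 2.11]. It produces a smooth separated DM stack $M\to\mathcal V^{ss}$ that is an isomorphism over the stable locus. The coarse space of $M$ is projective over $(\underline X\times\mathrm{Mat}_n)/\!/G$.

Each step blows up the locus of maximal stabilizer dimension and removes the strict transform of its saturation. These loci are $K$-invariant, so $M$ is a polarized $K$-stack. It has the following properties.

- **(M1)** The locus $\{\det\ne0\}\subset M$ is $X'$, and $[X'/K]=\mathfrak X$.
- **(M2)** $M$ contains $N$ as an open substack. The zero section $Y\subset N$ is a $K$-fixed component with normal bundle $E\otimes\mathbb C^n$.
- **(M3)** $M^\circ=N\cap X'$ is the frame bundle of $E|_Y$. So $[M^\circ/K]=Y$ is open in $[M/K]$.

The projection $p:[M/K]\to\mathfrak X$ restricts to the identity on $[X'/K]$. On the components of $IM$ whose automorphism acts trivially on $E$, pull back $t$ by $p$. Extend it by zero on the other components. This gives an insertion $\tilde t$ with coefficients in $H_K^*(IM)[z]$ that restricts to $t$ on $X'$.

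Until the end of §5, $T$ denotes the diagonal torus of $K$. Its parameters are $\lambda_1,\dots,\lambda_n$, and $\Delta=\prod_{i<j}(\lambda_i-\lambda_j)$. Define
$$f=\mathcal J_M(\tilde t)|_{IY},$$
the restriction to the zero section. By $K$-equivariance, $f$ is symmetric in the $\lambda_i$. We record its curve classes in $H_2([M/K];\mathbb Q)$ and complete with respect to the polarization of $M$.

On a component $Y_h$ of $IY$, let $E$ have Chern roots $e_1,\dots,e_n$ with ages $1>\theta_1\ge\dots\ge\theta_n\ge0$. Since $\det E$ is trivial,
$$\sum_a e_a=0,\qquad \nu:=\sum_a\theta_a\in\mathbb Z .$$
Put $R_h=H^*(Y_h)[z^{\pm1}]$. For a single variable $\lambda$, define
$$P(\lambda)=\prod_{a=1}^n(\lambda+e_a-\theta_az),\qquad (D\phi)(\lambda)=P(\lambda)\,\phi(\lambda-z),$$
$$\mathcal A=\bigcup_{d\ge0}\frac{1}{\prod_{j=1}^dP(\lambda+jz)}\,R_h[\lambda]=\bigcup_{d\ge0}D^{-d}R_h[\lambda].$$
Since $P$ is monic of degree $n$, we have $R_h[\lambda]=\bigoplus_{m\ge0}D^mR_h[\lambda]_{<n}$. Hence **$\mathcal A$ is a free $R_h[D^{\pm1}]$-module with basis $1,\lambda,\dots,\lambda^{n-1}$.** We regard $\mathcal A^{\otimes n}$, with the tensor product over $R_h$, as a space of rational functions of $\lambda_1,\dots,\lambda_n$.

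### 4.2. Two properties of $f$

**Lemma 4.1.** *Every $(Q,t)$-coefficient of $f|_{Y_h}$ lies in $\mathcal A^{\otimes n}$.*

*Proof.* We use the following observation twice. Suppose the expansion of a rational function at $z=\infty$ has coefficients polynomial in $\lambda$. Then its reduced denominator has no nonconstant factor depending only on $\lambda$, since such a factor would also divide the numerator.

Compute $f$ by $T$-localization. If the marking $x_0$ lies on a component mapped into $Y$, then $\psi_0$ is nilpotent. Otherwise that component covers an invariant curve leaving $Y$. By (M2), this curve leaves along one of the weight spaces $E\otimes\lambda_i$. So the weight of $\psi_0$ is a negative rational multiple of $\lambda_i$. By the observation, $f$ can have poles only along $z=0$ and along $\lambda_i+cz=0$ with $c\in\mathbb Q_{>0}$.

Fix $i$ and $c$. Apply Lemma 3.3 to $M$, with $k_i=-c$ and all other entries of $k$ zero. The class $A_k$ is non-localized, so the right side of (3.2) has no pole along $\lambda_i=0$. Substitute $\lambda_i\mapsto\lambda_i+cz$. We find that
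$$f|_{Y_h}\cdot\prod_a\ \prod_{0<b\le c,\ b\in-\theta_a+\mathbb Z}(\lambda_i+e_a+bz)$$
has no pole along $\lambda_i+cz=0$. The displayed product divides $\prod_{j=1}^dP(\lambda_i+jz)$ for large $d$. Each coefficient of $f$ has finitely many poles, so the lemma follows. ∎

Let $\mathbf c$ be the multiplicative class that sends a Chern root $x$ to $\prod_i(1+x/\lambda_i)^{-1}$. Its parameters are $s_j=\sum_is_j(\lambda_i)$, where $s_j(\lambda)=(j-1)!\,(-\lambda)^{-j}$.

**Lemma 4.2.** *Expanded in $\lambda_1^{-1},\dots,\lambda_n^{-1}$, the series $(\lambda_1\cdots\lambda_n)^\nu f$ lies on the $(E,\mathbf c)$-twisted cone of $Y$.*

*Proof.* This is Givental's localization argument. Let $t^+(z)$ be the sum of $\tilde t(z)|_{IY}$ and the contributions to $f$ in which $x_0$ lies on a component not mapped into $Y$. In these contributions $\psi_0$ has nonzero weight, so $t^+$ is regular at $z=0$.

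In every other contribution, $x_0$ lies on a maximal connected subcurve mapped into $Y$. Cut the curve at the nodes bounding this subcurve. By the splitting axiom, the sum over what can be attached at each of its other special points is the insertion $t^+(-\psi)$. The subcurve contributes $1/\mathrm{eu}\,R\pi_*u^*(E\otimes\mathbb C^n)$. Restriction to $IY$ contributes $\mathrm{eu}(E_0\otimes\mathbb C^n)$. So $f$ is the $J$-function with input $t^+$, twisted by the inverse Euler class of $E\otimes\mathbb C^n$.

This class differs from $\mathbf c$ by the factor $(\lambda_1\cdots\lambda_n)^{-\mathrm{rank}}$. Suppose the output sector is $h$ and the inputs have ages $\nu_1,\dots,\nu_m$. The marking $x_0$ has sector $h^{-1}$, of age $n-\mathrm{rank}\,E_0-\nu$. Since $\deg u^*E=0$, Riemann–Roch gives
$$\mathrm{rank}\,E_0-\mathrm{rank}\,R\pi_*u^*E=-\nu+\nu_1+\dots+\nu_m.$$
Therefore $(\lambda_1\cdots\lambda_n)^\nu f=\mathcal J_Y^{\mathrm{tw}}\big((\lambda_1\cdots\lambda_n)^\nu t^+\big)$. By Lemma 4.1, the expansion of $f$ at $z=0$ agrees with its expansion in the $\lambda_i^{-1}$. ∎

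## 5. Two Fourier transforms

### 5.1. A determinant identity

Fix a component $Y_h$, and let $D_i$ denote $D$ acting on the variable $\lambda_i$. By Lemma 4.1 we can write uniquely
$$\Delta f|_{Y_h}=\sum_{0\le a_1,\dots,a_n<n}c_a(D_1,\dots,D_n)\,\lambda_1^{a_1}\cdots\lambda_n^{a_n}.$$
Since $\Delta f$ is antisymmetric, the tensor $c_a(q,\dots,q)$ is antisymmetric in $a$. It is therefore a multiple of the tensor of coefficients of $\Delta=\det(\lambda_i^{n-j})$. Call this multiple $c_h(q)$. Each of its $(Q,t)$-coefficients lies in $R_h[q^{\pm1}]$.

**Lemma 5.1.** *Let $\ell_1,\dots,\ell_n$ be $R_h$-linear maps from $\mathcal A$ to an $R_h$-algebra. Suppose $\ell_i(D\phi)=q\,\ell_i(\phi)$ for an invertible element $q$. Put $\mathcal W=\det(\ell_i(\lambda^{n-j}))$. Then:*

1. *$(\ell_1\otimes\dots\otimes\ell_n)(\Delta f|_{Y_h})=c_h(q)\,\mathcal W$.*
2. *If $\ell_i(\lambda\phi)=(\delta+m_i)\ell_i(\phi)$ for a derivation $\delta$ and elements $m_i$, then $\delta\mathcal W=(\nu z-\sum_im_i)\,\mathcal W$.*

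*Proof.* Part 1 follows from the definition of $c_h$.

For part 2, note that $\ell_i(\lambda^n)=\ell_i(\lambda^n-P)+q\,\ell_i(1)$, because $P=D1$. So multiplication by $\lambda$ acts on the columns through a companion matrix. Since $n\ge2$, the term $q$ is off the diagonal. The trace is thus the coefficient of $\lambda^{n-1}$ in $\lambda^n-P$, which is $\nu z$. Now differentiate the determinant. ∎

Introduce a variable $S$ and define an $H^*(IY)$-valued series $\Psi$ by
$$\Psi|_{Y_h}=S^{\nu}\,c_h\big((-1)^{n-1}S\big).$$
Its $(Q,t)$-coefficients are Laurent polynomials in $S$, and $\Psi\equiv z$ modulo $(Q,t)$. We compute $\Psi$ in two ways.

### 5.2. The discrete transform

Put $|k|=\sum_ik_i$. The image of $\sigma_Y(k)$ in $H_2([M/K];\mathbb Q)$ depends only on $|k|$, and we write $Q^{\sigma_Y(k)}=S^{|k|}$. The determinant line bundle of $K$ has degree $|k|$ on this class and degree zero on curves in $M$. So $S$ is independent of the Novikov variables of $f$.

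**Proposition 5.2.** *Let $I_M=\sum_{[k]}I_{[k]}$ be the series (3.1) for the $K$-stack $M$, the insertion $\tilde t$, and the open substack $Y$ of (M3). This sum is finite in each coefficient, and $I_M=\Psi$.*

*Proof.* Fix $Y_h$, and put $\theta=(\theta_1,\dots,\theta_n)$ and $g=g_\theta$. The part of $[(M^\circ)^g/T]$ over $Y_h$ parametrizes splittings of $E$ into $n$ lines, with the $i$-th line in $E_{\theta_i}$. On it we have $\lambda_i=-e_i$.

The relevant component of $N^g$ is a vector bundle over $Y_h$. So the restriction of $A_k$ in (3.3) is obtained from $A_k|_{Y_h}$ by setting $\lambda_i=-e_i$. The cocharacters in (3.3) are those in $\theta+\mathbb Z^n$. By our ordering of the $\theta_i$, they satisfy $\epsilon(k)=(-1)^{(n-1)(|k|-\nu)}$.

Put $\gamma_b(\lambda)=\prod_a\gamma(\lambda+e_a;b,\theta_a)$. For $\phi\in\mathcal A$ define
$$\Xi_i(\phi)=\sum_{b\in\theta_i+\mathbb Z}q^{b-\theta_i}\,\big[\gamma_b(\lambda)\,\phi(\lambda+bz)\big]_{\lambda=-e_i}.$$
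Since $\gamma_{b-1}(\lambda)=P(\lambda+bz)\gamma_b(\lambda)$, we have
$$\gamma_b(\lambda)\,(D\phi)(\lambda+bz)=\gamma_{b-1}(\lambda)\,\phi(\lambda+(b-1)z).\tag{5.1}$$
For polynomial $\phi$, every bracket is regular along $\lambda=0$. The terms with $b<0$ vanish, because $\gamma_b$ then contains the factor $\lambda+e_i$. By (5.1), $\Xi_i(\phi)$ is a well-defined Laurent series in $q$ for all $\phi\in\mathcal A$. We also obtain
$$\Xi_i(D\phi)=q\,\Xi_i(\phi),\qquad \Xi_i(\lambda\phi)=(zq\partial_q+m_i)\,\Xi_i(\phi),\qquad m_i=\theta_iz-e_i .$$

In each coefficient, only those $k$ with entries bounded below contribute. This proves the finiteness claim. Formulas (3.2) and (3.3) give
$$\Delta_g\,\pi^*I_M=S^\nu\,(\Xi_1\otimes\dots\otimes\Xi_n)(\Delta f)\big|_{q=(-1)^{n-1}S}.$$

Since $\sum_im_i=\nu z$, Lemma 5.1(2) shows that $\mathcal W$ is independent of $q$. It therefore equals its constant term:
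$$\mathcal W=\prod_{i<j}(m_i-m_j)\cdot\prod_i\gamma_{\theta_i}(-e_i)=\frac{\prod_{i<j}(m_i-m_j)}{\prod_{\theta_i>\theta_j}(m_i-m_j)}=\Delta_g .$$
Lemma 5.1(1) now gives $\Delta_g\pi^*I_M=\Delta_g\pi^*\Psi$. We conclude by the injectivity in Proposition 3.4. ∎

### 5.3. The stationary-phase transform

Let $U(\lambda)$ be $\lambda^\nu$ times the inverse of (2.3) with $s_j=s_j(\lambda)$. Then $U(\lambda)=\lambda^\nu(1+O(\lambda^{-1}))$. Put
$$\Gamma(\lambda)=\lambda^{-n/2}\,e^{-n(\lambda\log\lambda-\lambda)/z}\,U(\lambda).$$
Using $\sum_ae_a=0$ and the convention $\partial^{-1}\log x=x\log x-x$, we have
$$\log\Gamma(\lambda)=\sum_a\sum_{m\ge0}\frac{B_m(\theta_a)}{m!}(-z\partial_\lambda)^{m-1}\log(\lambda+e_a).$$
The identity $(e^x-1)\sum_mB_m(\theta)x^{m-1}/m!=e^{\theta x}$ then gives
$$\Gamma(\lambda-z)=P(\lambda)\,\Gamma(\lambda).\tag{5.2}$$

We expand the formal integral $\int w^{n\lambda/z}\Gamma(\lambda)\phi(\lambda)\,d\lambda$ at the critical point $\lambda=w$. With $\lambda=we^x$, its phase is
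$$\frac{nw}{z}(1-x)e^x=\frac{nw}{z}\Big(1-\frac{x^2}2-\eta(x)\Big),\qquad \eta(x)=\sum_{j\ge3}\frac{(j-1)x^j}{j!}.$$
Accordingly, for $\phi\in\mathcal A$ expanded in $\lambda^{-1}$, we **define**
$$\Phi_w(\phi)=\Big\langle e^{-nw\eta(x)/z}\,e^{(1-n/2)x}\,U(we^x)\,\phi(we^x)\Big\rangle,\qquad \langle a\rangle=\exp\Big(\frac{z\,\partial_x^2}{2nw}\Big)a\,\Big|_{x=0}.$$
After the substitution $x=w^{-1/2}y$, the expression in brackets is a Laurent series in $w^{-1/2}$ with coefficients polynomial in $y$. So $\Phi_w(\phi)$ is a well-defined element of $R_h(\!(w^{-1})\!)$. Up to a factor independent of $w$, the formal integral stands for $w^{(1-n)/2}e^{nw/z}\Phi_w(\phi)$.

**Lemma 5.3.** *We have*

1. *$\Phi_w(\lambda^j)=w^{j+\nu}(1+O(w^{-1}))$;*
2. *$\Phi_w(D\phi)=w^n\,\Phi_w(\phi)$;*
3. *$\Phi_w(\lambda\phi)=\big(\tfrac zn\,w\partial_w+w-\tfrac{(n-1)z}{2n}\big)\Phi_w(\phi)$.*

*Proof.* Part 1 is immediate from the definition. The identity $\langle\partial_xa\rangle=(nw/z)\langle xa\rangle$ says that the formal integral of a total derivative vanishes.

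The conjugate of $z\partial_\lambda$ by $w^{n\lambda/z}\Gamma(\lambda)$ is $(z/w)e^{-x}\partial_x-nx+O(w^{-1})$. In the variable $y$ this operator is $O(w^{-1/2})$. So the Taylor series of the shift $e^{-z\partial_\lambda}$ converges, and the formal integral is invariant under $\lambda\mapsto\lambda-z$. By (5.2),
$$w^{n\lambda/z}\,\Gamma\cdot D\phi=w^n\,e^{-z\partial_\lambda}\big(w^{n\lambda/z}\,\Gamma\phi\big),$$
which proves part 2.

For part 3, apply $(z/n)w\partial_w$ under the integral. Differentiating at fixed $x$ and at fixed $\lambda$ differ by a total derivative. At fixed $\lambda$, the operator multiplies the integrand by $\lambda$. The prefactor $w^{(1-n)/2}e^{nw/z}$ accounts for the other two terms. ∎

**Proposition 5.4.** *The identity $\Psi=\mathcal J_Y([\Psi]_+-z)$ holds coefficientwise in Laurent polynomials in $S$.*

*Proof.* Let $\zeta=e^{2\pi i/n}$ and $w_j=\zeta^jw$ for $1\le j\le n$. Identify
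$$S=w_1\cdots w_n=(-1)^{n-1}w^n.$$
Apply Lemma 5.1 to $\ell_j=\Phi_{w_j}$ with $q=w^n$. Since $\sum_jw_j=0$, Lemmas 5.1(2) and 5.3(3) give
$$w\partial_w\mathcal W=\Big(n\nu+\frac{n(n-1)}2\Big)\mathcal W.$$
So $\mathcal W$ is a monomial in $w$. By Lemma 5.3(1) it equals $S^\nu\Delta(w_1,\dots,w_n)$. Lemma 5.1(1) therefore gives
$$\Psi=\frac{(\Phi_{w_1}\otimes\dots\otimes\Phi_{w_n})(\Delta f)}{\Delta(w_1,\dots,w_n)}.$$

Put $v=w^{-1/2}$ and $\lambda_j=w_je^{vy_j}$. Written out, the last formula is
$$\Psi=\exp\Big(\sum_j\frac{z\,\partial_{y_j}^2}{2n\zeta^j}\Big)\Big[\,b\,e^{a/z}\prod_jU(\lambda_j)\cdot f\,\Big]\Big|_{y=0},\tag{5.3}$$
where
$$a=-n\sum_jw_j\,\eta(vy_j),\qquad b=\frac{\Delta(\lambda_1,\dots,\lambda_n)}{\Delta(w_1,\dots,w_n)}\prod_je^{(1-n/2)vy_j}.$$
The scalars $a$ and $b-1$ lie in $v\,\mathbb C[y][[v]]$ and do not depend on the sector.

To apply §2 we must specify the base. Fix an Artinian quotient $(A,\mathfrak m)$ of the ring of power series in $(Q,t)$. Over $A$, the series $(\prod_j\lambda_j)^\nu f-z$ has coefficients in $\mathfrak m$ and bounded pole order in $v$. For large $e$, its coefficients therefore lie in the maximal ideal $\mathfrak m'$ of
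$$A'=\sum_{j\ge0}v^{-ej}\,\mathfrak m^j[[v]]\ \subset A(\!(v)\!).$$
The ring $A'$ is local and finite over $\mathbb C[[v]]$, hence complete. We work over the bases $(A'/\mathfrak m'^{\,j})[y_1,\dots,y_n]$.

By Lemma 4.2 and quantum Riemann–Roch, $\prod_jU(\lambda_j)\cdot f$ lies on $\mathcal L_Y$. By Lemma 2.1, each operation in (5.3) preserves $\mathcal L_Y$. Thus $\Psi=\mathcal J_Y([\Psi]_+-z)$ over $A'$, and so over $A(\!(v)\!)$.

Since $\Psi-z$ has coefficients in $\mathfrak m[S^{\pm1}]$, both sides have coefficients in $A[S^{\pm1}]$. As $A$ was arbitrary, the proposition follows. ∎

## 6. Proofs of the main results

### Proof of Theorem A

Propositions 5.2 and 5.4 give
$$I_M=\mathcal J_Y([I_M]_+-z).\tag{6.1}$$

Consider a gauged map of type $k$ contributing to $I_M$. The function $\det$ pulls back to a section of a line bundle on $C$. This line bundle has degree $|k|$ on the main component and is trivial on the bubbles. The section is nonzero at $x_\star$, so $|k|\ge0$. Hence $I_M$ contains no negative powers of $S$, and we may set $S=0$ in (6.1).

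If $|k|=0$, the section vanishes nowhere on the main component. It is constant on each tree of bubbles, so it vanishes nowhere on $C$. The map then lands in $[X'/K]=\mathfrak X$. Conversely, every gauged map landing in $[X'/K]$ has $|k|=0$. The obstruction theories agree because $[X'/K]$ is open in $[M/K]$. By Remark 3.1, $I_M|_{S=0}$ is therefore $I(t)$, with its classes recorded in $H_2([M/K];\mathbb Q)$.

Now apply $p_*$ to the curve classes. This recovers the original classes in $H_2(\mathfrak X;\mathbb Q)$, since $p$ is the identity on $[X'/K]$ and restricts to the inclusion $Y\subset\mathfrak X$ on the zero section. By Lemma 3.5, the identity at $S=0$ involves only finitely many classes of bounded $L$-degree, so the substitution is well defined. We obtain $I(t)=\mathcal J_Y([I(t)]_+-z)$. The support statement was proved in §3.4. ∎

### Proof of Corollary C

Take $G=T$ and $t=\tau$, so that $\mathcal J_X(\tau)=zJ_X(\tau)$. The action on $X^{ss}$ is free, so only integral $k$ contribute. Theorem B gives $I(\tau)=\sum_k\kappa(A_k)$.

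Let $\beta$ have image $k$ in $H_2(BT)$. By definition, the shift operator acts on the restriction to a fixed component $B$ by
$$\big(\widehat{\mathcal S}^{-\beta}J_X\big)|_B=Q^{\sigma_B(k)-\beta}\prod_a\gamma(\omega_a;\chi_a(k),0)\cdot(J_X|_B)(\lambda+kz).$$
Identifying $\widehat S^\beta$ with $Q^\beta$, we get $A_k=z\,\widehat S^\beta\,\widehat{\mathcal S}^{-\beta}J_X(\tau)$. So $I(\tau)$ is the series in the conjecture, and Theorem A applies. ∎

### Proof of Corollary D

Let $(R,\mathfrak n)$ be a base over $\Lambda$, and let $t'\in H^*(IY)[z]\otimes\mathfrak n$. By (3.4) and the surjectivity of $\kappa$, the equation $[I(t)]_+-z=t'$ can be solved by induction on powers of $\mathfrak n$. Theorem A then gives $I(t)=\mathcal J_Y(t')$.

For a free quotient of a smooth projective variety, $\kappa$ is surjective by Kirwan's theorem [Ki1]. Dually, $H_2(Y;\mathbb Q)\to H_2^G(X;\mathbb Q)$ is injective, so distinct curve classes of $Y$ stay distinct. Theorem B computes $I(t)$ from the $T$-equivariant theory of $X$. ∎

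### Proof of Corollary E

Enlarge $\Lambda$ to contain the images of the classes that occur for $Y_T$; Lemma 3.5 allows this. Choose $\phi_a\in H_G^*(X)$ whose images form a basis of $H^*(Y_T)^W$. Their images also span $H^*(Y)$. Put $t=\sum_at_a\phi_a$.

By Theorem A and (2.2), the two $I$-functions have the form
$$I_T(t)=z\,\Theta^{Y_T}_\tau\xi,\qquad I_G(t)=z\,\Theta^Y_\varphi\xi'.$$

For a root $\alpha$, let $\nabla_\alpha$ multiply the coefficient of $Q^\beta$ by $\alpha+\alpha(k)z$, where $k$ is the image of $\beta$ in $H_2(BT)$. By the divisor equation and the quantum differential equation, $\nabla_\alpha$ preserves $\Theta_\tau^{Y_T}H^*(Y_T)[z]$. Hence
$$\prod_{\alpha>0}\nabla_\alpha\,I_T=z\,\Theta^{Y_T}_\tau\mu$$
for some $\mu$ with coefficients polynomial in $z$.

Now specialize the Novikov variables. The specialization is $W$-invariant, so $\tau$ becomes $W$-invariant and $\mu$ becomes anti-invariant. By (3.4), the map $t\mapsto\tau$ is an invertible formal change of variables onto $H^*(Y_T)^W$. We may thus regard $\varphi$ as a function of $\tau$.

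Put $\Theta'=j\,\Theta^{Y_T}_\tau j^{-1}$. Theorem B with $g=1$ says that $I_G=z\,\Theta'j(\mu)$. Differentiating gives $\partial_{t_a}I_G\in\Theta'H^*(Y)[z]$.

We also have $\partial_{t_a}I_G=\Theta^Y_\varphi b_a$, where $b_a$ is polynomial in $z$ and $b_a\equiv\kappa_G(\phi_a)$ modulo $(Q,t)$. By Nakayama's lemma, the $b_a$ generate $H^*(Y)[z]\otimes R$ over $R[z]$ for every Artinian quotient $R$ of $\Lambda[[t]]$. So $\Theta'^{-1}\Theta^Y_\varphi$ preserves polynomials in $z$. It also equals $\mathrm{id}+O(z^{-1})$, and hence it is the identity. ∎
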